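\documentclass[conference]{IEEEtran}
\usepackage{cite,amsmath,amssymb,amsthm,mathtools}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\RM}{\mathrm{RM}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\cl}{cl}

\begin{document}
\title{Subcubes Determine the Weight Distribution and List Size of
Reed--Muller Codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
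We find the exact exponents of the cumulative weight distribution and the
worst-case list size of binary Reed--Muller (RM) codes of constant rate. For
every $w$ up to half the length, including sublinear $w$, the logarithms of
both quantities are determined to within $o(w)$. They agree with each other,
and they undergo a transition when $w$ is near the square of the minimum
distance. We also obtain the exponents of high-rate RM codes above this
transition.

The proof has three parts. First, we show that every subset of the Boolean
cube splits into a part of small rank and a part that is almost independent,
at two nearby polynomial degrees. Next, we combine this splitting with the
implicit interleaving of RM codes to replace a long code by one whose length
is only slightly larger than $w$. Finally, we count the words of the short
code and obtain a matching lower bound from direct sums of subcube codes.
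\end{abstract}

\section{Introduction}

The behavior of Reed--Muller (RM) codes~\cite{Muller,Reed} under random noise
is now well understood. They achieve capacity on erasure
channels~\cite{KKMPSU} and on binary memoryless symmetric
channels~\cite{RP,AS}, and scrambled RM codes achieve the symmetric capacity
of a broad class of finite-state channels~\cite{PKCR}.

An older question is how many codewords have a given
weight~\cite[Ch.~15]{MS}. At constant rate, the known upper and lower bounds
on this number differ in the exponent. The same holds for the list size,
which is the largest number of codewords in a Hamming ball of given radius.
Section~\ref{sec:history} reviews these bounds. This paper determines both
exponents.

Our starting point is the \emph{implicit interleaving} used by Pfister,
Kashyap, Chamberland, and Reeves~\cite{PKCR}. When the bits of an RM codeword
of length $2^m$ are grouped into blocks, the result is a word of an
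interleaved code whose components are shorter RM codes. The rates of the long
and short codes are asymptotically equal if the block size is
$2^{o(\sqrt m)}$.

The difficulty is that the weight distribution changes at relative weights
$2^{-\Theta(\sqrt m)}$. To make such a word dense, one needs blocks of size
$2^{\Theta(\sqrt m)}$, and the position of a one inside its block then appears
to cost $\Theta(\sqrt m)$ bits. Our main task is to show that these positions
carry almost no information. The argument proceeds as follows.

\vspace{1mm}
\noindent\emph{(i) Splitting a set of points.}
Theorem~\ref{thm:split} partitions any subset of $\F_2^m$ into two parts. On
the first, polynomials of degree slightly below $k$ span a small space. On the
second, polynomials of degree $k$ span almost everything. The two degrees
differ by $O(\sqrt{m\log m})$.

\vspace{1mm}
\noindent\emph{(ii) From a long code to a short one.}
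We group the coordinates into blocks of two, along a direction chosen by
averaging. The block parities of a codeword form a codeword of a shorter RM
code. For a sparse codeword, it remains to locate the one in each odd block.
On the first part of the splitting, the ones lie in a small set that is cheap
to describe and that rarely contains a whole block. On the second part, the
parity checks of one interleave locate them. Repeating this step gives
Theorem~\ref{thm:local}, which shortens the code until its length is close
to $w$.

\vspace{1mm}
\noindent\emph{(iii) Counting in the short code.}
For the short code, an inequality of Samorodnitsky~\cite{Sam2,HSS} turns
erasure capacity into an upper bound. A long RM code also contains a direct
sum of short ones, and we show that this direct sum attains the bound.

\vspace{1mm}
Below, $h$ is the binary entropy function and $\Phi$ is the standard normal
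distribution function.

\begin{thm}[Informal]\label{thm:informal}
Consider RM codes of length $N=2^m$ with rates tending to $R\in(0,1)$. Let
$w=N2^{-\ell}\le N/2$, where $\ell/\sqrt m\to c\in[0,\infty]$, and put
\[
\rho=\Phi\big(\Phi^{-1}(1-R)+c\big).
\]
Then the number of codewords of weight at most $w$ and the list size at
radius $w$ both have the form
\[
\begin{cases}
2^{o(w)}\,(2^\rho-1)^{-w}, & w/N\le 1-2^{-\rho},\\
2^{N(h(w/N)-\rho)+o(N)}, & w/N\ge 1-2^{-\rho}.
\end{cases}
\]
\end{thm}

\noindent
Theorem~\ref{thm:main} is a precise and more general version, and
Theorem~\ref{thm:high} treats high rates. As an example, take $R=1/2$. There
are about $2^{1.272w}$ codewords of weight at most $w$ when $w=\omega N$ and
$0<\omega\le0.292$. This falls to about $2^{0.337w}$ at $w=N2^{-\sqrt m}$,
and to $2^{o(w)}$ once $\ell/\sqrt m\to\infty$.

\section{Brief History of Weight Bounds for RM Codes}
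\label{sec:history}

Exact results are scarce. Sloane and Berlekamp found the weight distribution
of second-order codes~\cite{SB}. Kasami, Tokura, and Azumi described the
codewords whose weight is below $2.5$ times the minimum
distance~\cite{KT,KTA}. For larger weights and orders, short codes are studied
by computation~\cite{KGP} or by sampling~\cite{JRK}.

Asymptotic progress began with Kaufman, Lovett, and Porat~\cite{KLP}, who
approximated a sparse polynomial by a few of its derivatives. For fixed order,
this gives the logarithms of the weight distribution and the list size up to
constant factors. The method was extended to growing orders by Abbe, Shpilka,
and Wigderson~\cite{ASW} and sharpened by Sberlo and Shpilka~\cite{SS}. For
fixed $c>0$ in Theorem~\ref{thm:informal}, the bound of~\cite{SS}, in the form
used in~\cite{AS}, has an exponent of order $w\sqrt m$. That exponent becomes
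$o(w)$ only when $\ell$ has order $\sqrt{m\log m}$. The usual lower bound
counts all codewords supported on a subcube with about $2w$ points, and it has
exponent $2(1-\rho)w$.

Samorodnitsky~\cite{Sam1,Sam2} took a different route, based on norms of noisy
functions. His inequality bounds the weight distribution of any code that
achieves erasure capacity. It was used in~\cite{HSS} to show that constant-rate
RM codes correct a constant fraction of random errors. Related bounds appear
in~\cite{RS,KH}. For the weight distribution at $c=0$, the upper bound in
Theorem~\ref{thm:informal} is Samorodnitsky's. His exponent per unit weight
does not decrease with $c$, because it depends only on the rate of the whole
code.

The new results here are the matching lower bound, the sharp upper bound for
$c>0$, and the high-rate exponent. Besides the interleaving of~\cite{PKCR}, we
use derivatives as in~\cite{KLP} and a closure bound of Nie and
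Wang~\cite{NW}. Describing a small superset by a short fingerprint is the
strategy of the container method~\cite{BMS,ST}.

\subsection{Organization}

Section~\ref{sec:background} sets up notation and collects the known tools.
Section~\ref{sec:split} states the splitting theorem.
Section~\ref{sec:count} combines it with interleaving and states the main
results. Section~\ref{sec:conclusion} lists the cases that remain open. The
longer proofs are in the appendices.

\section{Background}\label{sec:background}

\subsection{Preliminaries}

We write $\log$ for the base-2 logarithm and $D(\cdot\|\cdot)$ for binary
relative entropy. A binary word is identified with its support, so $|u|$ is
its weight. Define
\[
K(n,k)\coloneqq\sum_{0\le i\le k}\binom ni,\qquad
\rho(n,k)\coloneqq 2^{-n}K(n,k).
\]
The central limit theorem gives, uniformly in $k$,
\begin{equation}\label{eq:clt}
\rho(n,k)=\Phi\big((2k-n)/\sqrt n\big)+o(1).
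\end{equation}

\begin{lem}[McDiarmid~\cite{McD}]\label{lem:conc}
Let $\xi$ have $n$ independent coordinates. Suppose that every point of an
event $\cA$ differs from every point of an event $\cB$ in more than $t$
coordinates. Then $\min\{\Pr(\cA),\Pr(\cB)\}\le e^{-t^2/(2n)}$.
\end{lem}

This is the bounded-differences inequality applied to the Hamming distance
from $\xi$ to $\cA$. That distance deviates from its mean by at least $t/2$ on
one of the two events. We only use semialgebraic events, for which the
distance is measurable.

\subsection{Reed--Muller Codes, Syndromes, and Rank}

For a binary affine space $V$ of dimension $n$, let $\cP_k(V)$ be the space of
functions $V\to\F_2$ of degree at most $k$. Thus $\RM(r,n)=\cP_r(\F_2^n)$. It
is convenient to index the codes by the order $d$ of the dual code:
\[
\cC_d(n)\coloneqq\cP_d(\F_2^n)^\perp=\RM(n-d-1,n).
\]
For $d<n$, this code has minimum distance $2^{d+1}$ and rate
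$1-\rho(n,d)$~\cite{MS}. For $d\ge n$, it is the zero code.

\begin{defn}
The \emph{order-$d$ syndrome} of $E\subseteq V$ is the linear functional
$q\mapsto\sum_{x\in E}q(x)$ on $\cP_d(V)$. Let $A_d(n,w)$ be the number of sets
of size at most $w$ with zero syndrome. Let $L_d(n,w)$ be the largest number of
sets of size at most $w$ that share a syndrome.
\end{defn}

Hence $A_d(n,w)$ is the cumulative weight distribution of $\cC_d(n)$, and
$L_d(n,w)\ge A_d(n,w)$ is its list size at radius $w$.

\begin{defn}
For $X\subseteq V$, the \emph{rank} $\rk_k(X)$ is the dimension of the
restriction of $\cP_k(V)$ to $X$. The \emph{null space} is
\[
\cN_k(X)\coloneqq\Big\{u\in\F_2^X:\sum_{x\in X}u(x)q(x)=0
\ \ \forall q\in\cP_k(V)\Big\},
\]
and its dimension is $\nul_k(X)=|X|-\rk_k(X)$. The \emph{closure} $\cl_k(X)$
is the set of $x\in V$ with $\rk_k(X\cup\{x\})=\rk_k(X)$.
\end{defn}

The rank is the dimension of the span of the evaluation functionals at the
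points of $X$, so it is monotone and subadditive. Also, $\cN_d(X)$ is the
subcode of $\cC_d(n)$ supported on $X$. A Hamming ball of radius $k$ is an
information set for $\cP_k$, so its $K(n,k)$ evaluation functionals form a
basis of the dual space of $\cP_k$.

\begin{lem}[Nie and Wang~\cite{NW}]\label{lem:closure}
For $X\subseteq\F_2^n$, we have $\rho(n,k)\,|\cl_k(X)|\le\rk_k(X)$.
\end{lem}
\begin{proof}
A ball of radius $k$ with a uniformly random center contains
$\rho(n,k)|\cl_k(X)|$ points of the closure on average. Their functionals are
independent, and the closure has rank $\rk_k(X)$.
\end{proof}

\subsection{Weight Bounds from Erasure Decoding}

A \emph{$\lambda$-random} set contains each coordinate independently with
probability $\lambda$. For a linear code $\cC$, let $\cC_S$ be the subcode
supported on $S$.

\begin{lem}[Samorodnitsky~\cite{Sam2,HSS}]\label{lem:sam}
Let $\cC$ be a binary linear code, let $0<\lambda\le1$, and put
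$\theta=2^\lambda-1$. If $S$ is $\lambda$-random, then every word $y$ satisfies
\[
\log\sum_{u\in\cC}\theta^{|u+y|}\le\E[\dim\cC_S].
\]
\end{lem}

\begin{thm}[Kudekar et al.~\cite{KKMPSU}]\label{thm:bec}
Consider RM codes with growing length and rates tending to $R\in(0,1)$, and
fix $\lambda<1-R$. Then the probability that a $\lambda$-random set supports a
nonzero codeword tends to zero.
\end{thm}

We use these two results in the following form.

\begin{lem}\label{lem:dense}
Let $n\to\infty$ with $\rho(n,d)\to\rho\in(0,1]$, and fix $\rho'\in(0,\rho)$.
For all large $n$, all $\lambda\in[\rho',1]$, and all $y$,
\[
\log\sum_{u\in\cC_d(n)}(2^\lambda-1)^{|u+y|}
\le(\lambda-\rho')2^n+2^{n/2}.
\]
\end{lem}
\begin{proof}
See Appendix~\ref{app:dense}, which also proves Lemma~\ref{lem:sam}.
\end{proof}

\section{Splitting via Random Orders}\label{sec:split}

By concentration of the binomial distribution, the rank of a subcube rises
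from almost zero to almost full within a window of $O(\sqrt n)$ degrees. A
general set can have many parts that rise at different degrees. The next
theorem shows that these parts can be separated, with no assumption on the
set.

\begin{thm}[Splitting]\label{thm:split}
Let $0<\eta<1$, and let $k\ge t$ be integers with $t\ge\sqrt{2n\ln(1/\eta)}$.
Then every $S\subseteq\F_2^n$ has a partition $S=B\cup G$ such that
\[
\rk_{k-t}(B)\le\eta|B|\qquad\text{and}\qquad\nul_k(G)\le\eta|G|.
\]
\end{thm}
\begin{proof}
See Appendix~\ref{app:split}.
\end{proof}

\begin{rem}
The proof orders the points by a fixed potential plus a random linear form. It
then asks whether a given point is the first point of some null vector. If the
answer is yes, it remains yes after changing one coefficient of the linear
form and lowering the degree by one. Lemma~\ref{lem:conc} therefore gives a
sharp threshold for each point. The potential is chosen so that all points
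pass their thresholds together.

Lexicographic orders on point sets are used to study polynomial ideals
in~\cite{FRR}. Choosing a potential by convex optimization is analogous to
Forster's scaling~\cite{Forster}, and the random perturbation is as
in~\cite{PY}.
\end{rem}

\section{Counting Codewords via Block Interleaving}\label{sec:count}

\subsection{Blocks of Two}

Let $V=\F_2^n$ and fix a nonzero $e\in V$. The pairs $\bar x=\{x,x+e\}$ are
the \emph{blocks}, and they form the space $Q=V/\{0,e\}$. Choose a linear form
$z$ with $z(e)=1$. The hyperplanes $z=0$ and $z=1$ are the two
\emph{interleaves}, and each is an affine copy of $Q$. In terms of syndromes,
implicit interleaving reads as follows.

\begin{lem}\label{lem:inter}
Suppose that $E\subseteq V$ has at most one point in each block, and let
$S\subseteq Q$ be the set of blocks that it meets. Then the order-$d$ syndrome
of $E$ determines
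\begin{enumerate}
\item the order-$d$ syndrome of $S$ in $Q$, and
\item the order-$(d-1)$ syndrome of $\{\bar x:x\in E,\ z(x)=1\}$.
\end{enumerate}
\end{lem}
\begin{proof}
Evaluate the syndrome of $E$ at $q(\bar x)$ for $q\in\cP_d(Q)$, and at
$z(x)q(\bar x)$ for $q\in\cP_{d-1}(Q)$.
\end{proof}

Thus $S$ belongs to a list for a code of half the length. The following
theorem rests on the fact that $E$ can be recovered from $S$ and a very short
description.

\begin{thm}[Localization]\label{thm:local}
Let $m\ge2$, $n\le m$, $w\ge1$, and $t=\lceil\sqrt{12m\ln m}\,\rceil$. If
$K(n,d-1-t)\ge m^3w$, then
\[
\log L_d(m,w)\le\log L_d(n,w)+m^2+14w/m.
\]
\end{thm}
\begin{proof}
See Appendix~\ref{app:local}.
\end{proof}

\subsection{RM Codes and Direct Sums of Subcubes}

The blocked code lies inside an interleaved code. For the lower bound, we use
an inclusion in the opposite direction.

\begin{lem}\label{lem:sum}
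If $n\le m$ and $1\le k\le2^{m-n}$, then $A_d(m,kw)\ge A_d(n,w)^k$.
\end{lem}
\begin{proof}
Place a word of $\cC_d(n)$ on each of $k$ parallel subcubes of dimension $n$.
A polynomial of degree at most $d$ restricts to such a polynomial on each
subcube. Hence the union has zero syndrome.
\end{proof}

We apply this to short codewords whose density is just large enough for the
short code to behave like a random one.

\begin{lem}\label{lem:binom}
Let $n\to\infty$ with $\rho(n,d)\to\rho\in(0,1)$, and fix $\omega$ with
$1-2^{-\rho}<\omega\le1/2$. Then
\[
\log A_d(n,\omega2^n)\ge2^n\big(h(\omega)-\rho-o(1)\big).
\]
\end{lem}
\begin{proof}
See Appendix~\ref{app:binom}.
\end{proof}

\subsection{Main Results}

In this subsection, $d$ and $w$ depend on $m$, and we consider
$\RM(m-d-1,m)$ with $N=2^m$ as $m\to\infty$. If $w<2^d$, then
$A_d(m,w)=L_d(m,w)=1$ by the minimum distance, so we leave out this case.

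\begin{thm}[Weight and list-size exponents]\label{thm:main}
Suppose that $\liminf d/m>0$, that $2^d\le w\le N/2$, and that
\[
\frac wN\to\omega,\qquad
\frac{2d-\log w}{\sqrt{\log w}}\to\tau\in(-\infty,\infty].
\]
Put $\rho=\Phi(\tau)$ and $\omega_*=1-2^{-\rho}$. Then $\frac1w\log A_d(m,w)$
and $\frac1w\log L_d(m,w)$ both converge to
\[
\begin{cases}
-\log(2^\rho-1), & \omega\le\omega_*,\\
(h(\omega)-\rho)/\omega, & \omega\ge\omega_*.
\end{cases}
\]
\end{thm}
\begin{proof}
See Appendix~\ref{app:main}.
\end{proof}

If the rates tend to $R\in(0,1)$, then \eqref{eq:clt} gives
$(2d-m)/\sqrt m\to\Phi^{-1}(1-R)$. In the notation of
Theorem~\ref{thm:informal}, we then have $\tau=\Phi^{-1}(1-R)+c$. Every
sequence of weights has a subsequence along which $\omega$ and $\tau$ exist,
so the theorem covers all weights of a constant-rate code.

The parameter $\tau$ compares $w$ with the square of the minimum distance and
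does not involve $m$. The number $\rho$ is the fraction of parity checks in a
subcube code of length about $w$. For high-rate codes, $w$ can be far above
the square of the minimum distance, and the count is then superexponential
in $w$.

\begin{thm}[High rates]\label{thm:high}
Suppose that $d/m\to\gamma\in(0,1/2)$ and $(\log w)/m\to\beta\in(2\gamma,1)$.
Let $\alpha$ be the largest number in $(\beta,1]$ with
$\alpha\,h(\gamma/\alpha)\le\beta$. Then $\log A_d(m,w)$ and $\log L_d(m,w)$
both have the form
\[
(\alpha-\beta+o(1))\,wm.
\]
\end{thm}
\begin{proof}
See Appendix~\ref{app:high}.
\end{proof}

The passage from bit error to block error in~\cite{AS} uses a union bound over
low-weight codewords. We can now say exactly how far such a bound extends.

\begin{cor}
Fix $R,Z\in(0,1)$ and $c\in(0,\infty)$. Consider RM codes with rates tending
to $R$, and let $w=\lfloor N2^{-c\sqrt m}\rfloor$ and
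$\rho=\Phi(\Phi^{-1}(1-R)+c)$. Then the sum of $Z^{|u|}$ over the codewords
with $0<|u|\le w$ tends to zero if $Z<2^\rho-1$, and to infinity if
$Z>2^\rho-1$.
\end{cor}
\begin{proof}
Smaller weights have larger values of $\tau$. By passing to subsequences,
Theorem~\ref{thm:main} gives $A_d(m,v)\le2^{o(v)}(2^\rho-1)^{-v}$ uniformly
for $2^{d+1}\le v\le w$. If $Z<2^\rho-1$, the sum is therefore bounded by a
geometric tail starting at $2^{d+1}$. For the other direction, the sum is at
least $(A_d(m,w)-1)Z^w$.
\end{proof}

\section{Conclusion and Open Problems}\label{sec:conclusion}

We have determined the exponents of the weight distribution and the list size
of constant-rate RM codes, and of high-rate RM codes at weights well above the
square of the minimum distance. In each case, codewords supported on a union
of parallel subcubes attain the exponent, and no Hamming ball has a larger
exponent than the one centered at the origin.

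The following questions are not answered here.
\begin{itemize}
\setlength{\itemsep}{0.5mm}
\item \emph{Below the transition.} When $\tau=\infty$,
Theorem~\ref{thm:main} says only that the exponent is $o(w)$. We do not give
its leading term.

\item \emph{Between the two theorems.} For high-rate codes, neither theorem
covers weights with $\tau=-\infty$ and $\log w=(2+o(1))d$.

\item \emph{Individual weights.} Our counts are cumulative. A lower bound for
one prescribed weight must also respect the divisibility constraints of the
code.

\item \emph{Small dual order.} Theorem~\ref{thm:local} gives up
$\Theta(\sqrt{m\log m})$ in the degree, so it says nothing for fixed $d$.

\item \emph{Larger fields.} Does an analogue of Theorem~\ref{thm:main} hold
for generalized RM codes?
\end{itemize}

\appendices

\section{Proofs of Lemmas~\ref{lem:sam} and~\ref{lem:dense}}
\label{app:dense}

\begin{proof}[Proof of Lemma~\ref{lem:sam}]
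Put $Z(\cC)=\max_y\sum_{u\in\cC}\theta^{|u+y|}$ and
$\nu(\cC)=\E[\dim\cC_S]$. We prove $\log Z(\cC)\le\nu(\cC)$ by induction on the
length, the case of length zero being trivial. Let $\cC^s$ and $\cC^p$ be
obtained by shortening and puncturing the last coordinate.

If that coordinate is always zero, then $Z$ and $\nu$ are the same for $\cC$
and $\cC^s$. If $\cC$ contains its unit vector, then
$Z(\cC)=2^\lambda Z(\cC^s)$ and $\nu(\cC)=\nu(\cC^s)+\lambda$. Both cases
follow from the induction hypothesis.

Otherwise, puncturing is injective and $\cC^s$ has index two in $\cC^p$. It
follows that $\zeta\coloneqq Z(\cC^p)/Z(\cC^s)$ lies in $[1,2]$ and
\[
\nu(\cC)=(1-\lambda)\nu(\cC^s)+\lambda\nu(\cC^p).
\]
Split the sum over a coset of $\cC$ according to its last bit. This gives
$Z_0+\theta Z_1$, where $Z_0\le Z(\cC^s)$ and $Z_0+Z_1\le Z(\cC^p)$. Hence
\[
Z(\cC)\le Z(\cC^s)\big(1+\theta(\zeta-1)\big)\le Z(\cC^s)\,\zeta^\lambda,
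\]
because the concave function $\zeta^\lambda$ lies above its chord on $[1,2]$.
Taking logarithms completes the induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dense}]
Let $S'$ be $\rho'$-random and put $J=\nul_d(S')$. By Theorem~\ref{thm:bec},
we have $\Pr(J=0)\ge1/2$ for large $n$. If $\rho=1$, we apply that theorem to
a larger RM code whose rate tends to $(1-\rho')/2$.

Adding one point changes the nullity by at most one. The Efron--Stein
inequality therefore gives $\operatorname{Var}(J)\le2^n/4$. Since
$\Pr(J=0)(\E J)^2\le\operatorname{Var}(J)$, we get $\E J\le2^{n/2}$.

Now couple a $\lambda$-random set $S$ so that it contains $S'$. Then
$\nul_d(S)\le J+|S\setminus S'|$, and the expectation of the last term is
$(\lambda-\rho')2^n$. Lemma~\ref{lem:sam} gives the result.
\end{proof}

\section{Proof of Theorem~\ref{thm:split}}\label{app:split}

\begin{proof}
We prove the following claim.

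\smallskip
\emph{If $\nul_k(S)>\eta|S|$, then some nonempty $W\subseteq S$ has
$\rk_{k-t}(W)\le\eta|W|$.}
\smallskip

The theorem follows by moving $W$ into $B$ and repeating with the remaining
points. The process stops at a set $G$ with $\nul_k(G)\le\eta|G|$, and
subadditivity of the rank gives $\rk_{k-t}(B)\le\eta|B|$.

\paragraph*{Step 1: Choose a densest subset}
Let $W$ maximize $\nul_k(W)/|W|$ among the nonempty subsets of $S$. Call the
maximum $\mu$, so that $\mu>\eta$, and put $\cD=\cN_k(W)$. For $X\subseteq W$,
the words of $\cD$ that vanish on $X$ form the space $\cN_k(W\setminus X)$.
Hence the restriction of $\cD$ to $X$ satisfies
\begin{equation}\label{eq:uniform}
\dim\cD|_X\ge\mu|W|-\mu|W\setminus X|=\mu|X|,
\end{equation}
with equality for $X=W$.

\paragraph*{Step 2: Order the points at random}
Let $a\in\mathbb R^W$, and let $\xi$ be uniform on $[0,1]^n$. Give each
$x\in W$ the real score
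\[
s_\xi(x)\coloneqq a_x+\sum_{i:\,x_i=1}\xi_i.
\]
For each fixed $a$, the scores are distinct with probability one.

Say that $x$ is \emph{$\xi$-leading} in a subspace $\cD'\subseteq\F_2^W$ if
some $u\in\cD'$ has $u(x)=1$ and vanishes at every point of higher score. When
the scores are distinct, the leading points form the information set of
$\cD'$ that is found greedily in order of decreasing score. There are
$\dim\cD'$ of them, and they form the unique information set of largest total
score~\cite{Edm}. Let $p_x(a)$ be the probability that $x$ is $\xi$-leading
in $\cD$.

\paragraph*{Step 3: Equalize the probabilities}
Define
\[
F(a)\coloneqq\E\Big[\max_I\sum_{x\in I}s_\xi(x)\Big]-\mu\sum_{x\in W}a_x,
\]
where $I$ ranges over the information sets of $\cD$.

This function is continuous and nonnegative. To see the latter, list the
points by decreasing $a_x$ and let $I$ be the greedy information set. By
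\eqref{eq:uniform}, it contains at least $\mu j$ of the first $j$ points, with
equality at $j=|W|$. Summation by parts gives
$\sum_{x\in I}a_x\ge\mu\sum_{x\in W}a_x$, and we also have $s_\xi(x)\ge a_x$.

The maximum in $F$ is Lipschitz in $a$, and its maximizer is almost surely
unique. Dominated convergence shows that, at every $a$,
\[
\partial F/\partial a_x=p_x(a)-\mu.
\]
For $\delta>0$, let $a$ minimize $F(a)+\delta\|a\|_2^2$. Then
$\delta\|a\|_2^2\le F(0)$, and so
\[
|p_x(a)-\mu|=2\delta|a_x|\le2\sqrt{\delta F(0)}.
\]
Since $\mu>\eta$, a small $\delta$ gives $p_x(a)>\eta$ for all $x\in W$. We
fix this $a$.

\paragraph*{Step 4: Lower the degree}
Suppose that $x$ is $\xi$-leading in $\cD$, as shown by the word $u$. Let
$\xi'$ differ from $\xi$ only on a set $J$ of at most $t$ coordinates. Define
\[
u'(y)\coloneqq u(y)\prod_{i\in J}(1+x_i+y_i).
\]
The product has degree at most $t$ in $y$, so $u'\in\cN_{k-t}(W)$. Also,
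$u'(x)=1$. Every $y$ in the support of $u'$ lies in the support of $u$ and
agrees with $x$ on $J$. Therefore
\[
s_{\xi'}(y)-s_{\xi'}(x)=s_\xi(y)-s_\xi(x)\le0,
\]
and $x$ is $\xi'$-leading in $\cN_{k-t}(W)$.

\paragraph*{Step 5: Apply concentration}
Let $\cA$ be the event that $x$ is leading in $\cD$, and let $\cB$ be the
event that $x$ is not leading in $\cN_{k-t}(W)$. Step~4 shows that these
events are at Hamming distance greater than $t$. Since
$\Pr(\cA)>\eta\ge e^{-t^2/(2n)}$, Lemma~\ref{lem:conc} gives
$\Pr(\cB)\le\eta$.

The number of points that are not leading in $\cN_{k-t}(W)$ is almost surely
equal to $\rk_{k-t}(W)$. Summing over $x$ gives $\rk_{k-t}(W)\le\eta|W|$,
which proves the claim.
\end{proof}

\section{Proof of Theorem~\ref{thm:local}}\label{app:local}

\begin{proof}
Put $\kappa=m^3$ and $d'=d-1-t$. Fix $j$ with $n<j\le m$, and note that
$\kappa w\le K(j,d')\le2^j$. We will show that
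\begin{equation}\label{eq:step}
\log\frac{L_d(j,w)}{L_d(j-1,w)}\le j+\frac{7(j+1)w}{\kappa}.
\end{equation}
Summing over $j$ then proves the theorem.

Fix a syndrome, and let $E\subseteq V=\F_2^j$ have this syndrome and size at
most $w$. We construct a description from which $E$ can be recovered.

\paragraph*{Step 1: Build a container}
Choose $U\subseteq E$ to maximize $|U|-\kappa\rk_{d'}(U)$. Comparison with the
empty set gives $\rk_{d'}(U)\le w/\kappa$. Comparison with $U\cup H$, together
with subadditivity, gives
\begin{equation}\label{eq:capture}
|H\setminus U|\le\kappa\rk_{d'}(H)\quad\text{for all }H\subseteq E.
\end{equation}
Let $T\subseteq U$ consist of $\rk_{d'}(U)$ points with independent
functionals, and put $\Omega=\cl_{d'}(T)$. Then $|T|\le w/\kappa$ and
$U\subseteq\Omega$. Lemma~\ref{lem:closure} gives
\[
|\Omega|\le\frac{2^j\,w}{\kappa K(j,d')}\le\frac{2^j}{\kappa^2}.
\]

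\paragraph*{Step 2: Choose the blocks}
For a nonzero $e\in V$, define
\[
X\coloneqq\{x\in E:x+e\in\Omega\cup E\}.
\]
The average of $|X|$ over $e$ is at most
$w(|\Omega|+w)/(2^j-1)\le3w/\kappa$. Fix an $e$ with $|X|\le3w/\kappa$, and
let $z$ be a linear form with $z(e)=1$, chosen by a fixed rule.

The set $E'=E\setminus X$ has at most one point in each block, and its
syndrome is determined by $X$. Let $S\subseteq Q$ be the set of blocks that
$E'$ meets. By Lemma~\ref{lem:inter}, there are at most $L_d(j-1,w)$
possibilities for $S$ once $e$ and $X$ are given.

\paragraph*{Step 3: Split the occupied blocks}
Apply Theorem~\ref{thm:split} to $S$ with $k=d-1$ and $\eta=\kappa^{-2}$. This
is allowed because $t\ge\sqrt{12(j-1)\ln m}$ and $d'\ge0$. We obtain a
partition $S=B\cup G$ with
\[
\rk_{d'}(B)\le w/\kappa^2,\qquad\nul_{d-1}(G)\le w/\kappa^2.
\]
We take the first such partition in a fixed ordering, so it can be computed
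from $S$.

\paragraph*{Step 4: Locate the points over $B$}
Let $H=\{x\in E':\bar x\in B\}$. The part of $H$ in either interleave is an
affine copy of a subset of $B$. Hence $\rk_{d'}(H)\le2w/\kappa^2$. By
\eqref{eq:capture}, the set $Y\coloneqq H\setminus U$ has at most $2w/\kappa$
points.

Now consider a block of $B$ that does not meet $Y$. Its point $x\in E'$ lies
in $U\subseteq\Omega$. Its other point $x+e$ lies outside $\Omega$, because
$x\notin X$. Thus $x$ is the only point of $\Omega$ in the block. It follows
that $e$, $T$, $Y$, and $S$ determine $H$.

\paragraph*{Step 5: Locate the points over $G$}
It remains to specify the word $b\in\F_2^S$ given by $b(\bar x)=z(x)$ for
$x\in E'$. Step~4 determines $b$ on $B$, and Lemma~\ref{lem:inter} determines
its order-$(d-1)$ syndrome. Any two candidates therefore differ by an element
of $\cN_{d-1}(G)$. This leaves at most $2^{w/\kappa^2}$ possibilities.

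\paragraph*{Step 6: Count the descriptions}
The data $(e,T,X,Y,S,b)$ determine $E$. There are fewer than $2^j$ choices for
$e$. The space $V$ has at most $2^{(j+1)v}$ subsets of size at most $v$, so
there are at most $2^{6(j+1)w/\kappa}$ choices for $(T,X,Y)$. Multiplying by
the counts in Steps~2 and~5 gives \eqref{eq:step}.
\end{proof}

\section{Proof of Lemma~\ref{lem:binom}}\label{app:binom}

\begin{proof}
Put $M=2^n$. For $p\in(1-2^{-\rho},1/2]$, define $\theta_p=p/(1-p)$ and
$Z(p)=\sum_{u\in\cC_d(n)}\theta_p^{|u|}$. The MacWilliams identity gives
\[
Z(p)=2^{-K(n,d)}\sum_{q\in\cP_d}(1+\theta_p)^{M-|q|}(1-\theta_p)^{|q|}.
\]
All terms are nonnegative, so the term $q=0$ is a lower bound. For an upper
bound, apply Lemma~\ref{lem:dense} with $\lambda=-\log(1-p)>\rho$ and let
$\rho'\uparrow\rho$. Together, these give
\begin{equation}\label{eq:free}
\log Z(p)=M\big(-\log(1-p)-\rho\big)+o(M).
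\end{equation}

Fix $1-2^{-\rho}<p'<p<\omega$. By \eqref{eq:free}, the terms of $Z(p)$ with
$|u|\ge\omega M$ sum to at most
\[
(\theta_p/\theta_\omega)^{\omega M}Z(\omega)
=2^{-MD(\omega\|p)+o(M)}Z(p).
\]
In the same way, the terms with $|u|\le p'M$ sum to at most
$2^{-MD(p'\|p)+o(M)}Z(p)$. The remaining terms therefore contribute at least
$Z(p)/2$ for large $n$. Each of them is at most $\theta_p^{p'M}$, so
\[
A_d(n,\omega M)\ge\tfrac12Z(p)\,\theta_p^{-p'M}.
\]
Use \eqref{eq:free} and let $p'$ and $p$ tend to $\omega$. The exponent tends
to $h(\omega)-\rho$, because
$h(\omega)=-\log(1-\omega)-\omega\log\theta_\omega$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{app:main}

\begin{proof}
Since $A_d\le L_d$, it suffices to bound $L_d$ from above and $A_d$ from
below. The two expressions in the theorem agree at $\omega=\omega_*$, because
\begin{equation}\label{eq:tangent}
h(\omega_*)-\rho=-\omega_*\log(2^\rho-1).
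\end{equation}

\paragraph*{Step 1: Identify the local rate}
Put $n_0=\lceil\log w\rceil$. The assumptions give $n_0=\Theta(m)$. By
\eqref{eq:clt},
\begin{equation}\label{eq:rate}
\rho(n,d)\to\rho\quad\text{whenever }n=n_0+o(\sqrt m).
\end{equation}
If $\omega>0$, this applies to $n=m$.

\paragraph*{Step 2: Shorten the code}
Let $n=\min\{m,n_0+\lceil m^{1/4}\rceil\}$. We claim that
\begin{equation}\label{eq:short}
\log L_d(m,w)\le\log L_d(n,w)+o(w).
\end{equation}
There is nothing to prove if $n=m$. Otherwise, take $t$ as in
Theorem~\ref{thm:local} and put $k=\min\{d-1-t,\lfloor n/2\rfloor\}$. Since
$\tau>-\infty$, we have $k=n/2-O(\sqrt{m\log m})$. Thus
$n(1-h(k/n))=O(\log m)$, and
\[
K(n,d-1-t)\ge\binom nk\ge\frac{2^{nh(k/n)}}{n+1}\ge\frac{2^n}{m^{O(1)}}.
\]
This exceeds $m^3w$ for large $m$, because $2^n\ge2^{m^{1/4}}w$.
Theorem~\ref{thm:local} now gives \eqref{eq:short}, since $w$ is exponential
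in $m$.

\paragraph*{Step 3: Bound the short list}
Fix $\rho'\in(0,\rho)$ and $\lambda\in[\rho',1]$, and put
$\theta=2^\lambda-1$. Each word in a list at radius $w$ contributes at least
$\theta^w$ to the sum in Lemma~\ref{lem:dense}. Using \eqref{eq:rate} and
$2^{n/2}=o(w)$, we get
\[
\log L_d(n,w)\le-w\log\theta+(\lambda-\rho')2^n+o(w).
\]
If $\omega\le\omega_*$, take $\lambda=\rho'$. The bound becomes
$-w\log(2^{\rho'}-1)+o(w)$. If $\omega>\omega_*$, then $n=m$ for large $m$,
and we take $\lambda=-\log(1-\omega)$. The bound becomes
$N(h(\omega)-\rho')+o(N)$. Letting $\rho'\uparrow\rho$ proves the upper bound
in both cases.

\paragraph*{Step 4: Lower bound for $\omega>\omega_*$}
Here $\rho<1$. For $p\in(\omega_*,\omega)$, we have $w\ge pN$ for large $m$.
Lemma~\ref{lem:binom} with $n=m$ gives
$\log A_d(m,w)\ge N(h(p)-\rho-o(1))$. Now let $p\uparrow\omega$.

\paragraph*{Step 5: Lower bound for $\omega\le\omega_*$}
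If $\rho=1$, the claimed limit is zero and the lower bound is trivial.
Otherwise, fix $p\in(\omega_*,1/2)$ and put
\[
n_1=n_0-\lceil\log m\rceil,\qquad k_1=\lfloor w/(p2^{n_1})\rfloor.
\]
Then $k_1\to\infty$. Since $\omega<p$, we also have $k_12^{n_1}\le w/p\le N$
for large $m$. Lemmas~\ref{lem:sum} and~\ref{lem:binom}, with
\eqref{eq:rate}, give
\begin{align*}
\log A_d(m,w)&\ge k_1\log A_d(n_1,p2^{n_1})\\
&\ge w\Big(\frac{h(p)-\rho}{p}-o(1)\Big).
\end{align*}
Letting $p\downarrow\omega_*$ and using \eqref{eq:tangent} completes the
proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:high}}\label{app:high}

\begin{proof}
The function $g(a)=a\,h(\gamma/a)$ is continuous and strictly increasing on
$[2\gamma,1]$, and $g(\beta)<\beta$. Hence $\alpha$ is well defined. If
$n/m\to a>2\gamma$ and $k/m\to\gamma$, then
\begin{equation}\label{eq:entropy}
\log K(n,k)=(g(a)+o(1))m.
\end{equation}

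\paragraph*{Step 1: Upper bound}
If $\alpha=1$, take $a=1$ and $n=m$. Otherwise, fix $a\in(\alpha,1)$ and take
$n=\lceil am\rceil$. In the latter case $g(a)>\beta$, so \eqref{eq:entropy}
verifies the hypothesis of Theorem~\ref{thm:local}. In both cases, we bound
$L_d(n,w)$ by the number of all sets of size at most $w$. This gives
\begin{align*}
\log L_d(m,w)&\le w\log(e2^n/w)+o(w)\\
&=(a-\beta+o(1))\,wm.
\end{align*}
If $\alpha<1$, let $a\downarrow\alpha$.

\paragraph*{Step 2: Lower bound}
Fix $a\in(\beta,\alpha)$ and put $n=\lfloor am\rfloor$ and $K=K(n,d)$. Since
$g(a)<\beta$, equation \eqref{eq:entropy} gives $K=o(w)$.

Fix a ball of radius $d$ in $\F_2^n$. Its $K$ evaluation functionals form a
basis for the order-$d$ syndromes. Thus any set of $\lfloor w\rfloor-K$ points
outside the ball can be completed inside the ball to a codeword of weight at
most $w$. Different sets give different codewords. By Lemma~\ref{lem:sum},
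\[
\log A_d(m,w)\ge\log\binom{2^n-K}{\lfloor w\rfloor-K}
\ge(a-\beta-o(1))\,wm.
\]
Letting $a\uparrow\alpha$ completes the proof.
\end{proof}

\end{document}
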